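# Meromorphic endomorphisms of non-algebraic compact Kähler manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We describe the dominant meromorphic self-maps of compact Kähler manifolds of any dimension, modulo rational self-maps of projective varieties. The only further ingredients are affine maps of tori, bimeromorphic maps of symplectic varieties without divisors, and isogenies of linear algebraic groups.

## 1. Introduction

In this paper an *endomorphism* of a compact Kähler manifold $X$ is a dominant **meromorphic** map $f:X\dashrightarrow X$ of any degree. Höring and Peternell [HP11] classified the non-algebraic Kähler threefolds with a holomorphic endomorphism of degree at least two. In higher dimension there are structure theorems for special classes of maps, such as nearly étale maps of projective manifolds [NZ09] and int-amplified holomorphic maps (see [MZ26]). An arbitrary endomorphism need not become holomorphic on any model, and what is known about its structure mainly concerns the fibrations it preserves [AC08, NZ09, DNT12].

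We determine, in every dimension, what an arbitrary endomorphism can do along the fibres of the algebraic reduction $X\dashrightarrow A(X)$. We begin with a numerical consequence.

**1.1. Theorem.** *Let $f$ be an endomorphism of a compact Kähler manifold $X$. Then the dynamical degrees of $f$ relative to the algebraic reduction are algebraic integers. In particular, if $a(X)\le 1$, all dynamical degrees of $f$ are algebraic integers.*

The bound on $a(X)$ is optimal. There is a rational self-map of $\mathbb P^2$ with a transcendental dynamical degree [BDJ20], and one can multiply $\mathbb P^2$ by any manifold of algebraic dimension zero.

The structure theorems use the following terms.

- A *first integral* is a non-constant meromorphic function $v$ with $v\circ f=v$.
- An *equivariant cover* is a generically finite dominant map $X'\dashrightarrow X$ together with an endomorphism of $X'$ lifting an iterate of $f$.
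- A variety $Z$ is *of symplectic type* if it is a product, possibly empty, of irreducible symplectic varieties, contains no divisor, and has no non-trivial quasi-étale cover.

The non-uniruled case is covered by the next two statements.

**1.2. Theorem.** *A compact Kähler manifold which is not uniruled has a normal Kähler model $X$, with holomorphic algebraic reduction $X\to B$, such that the following holds.*

1. *A very general fibre $X_b$ has a quasi-étale cover $T_b\times Z_b$, where $T_b$ is a torus and $Z_b$ is of symplectic type.*
2. *Let $f$ be an endomorphism of $X$, inducing $g$ on $B$. For very general $b$, and after replacing $T_b$ by an étale cover, $f:X_b\dashrightarrow X_{g(b)}$ lifts to the product of an affine map $T_b\to T_{g(b)}$ and a bimeromorphic map $Z_b\dashrightarrow Z_{g(b)}$.*

By [AC08], an iterate of any endomorphism is a family of endomorphisms whose very general member has no first integral. For such maps the splitting is global.

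**1.3. Theorem.** *Let $X$ be a compact Kähler manifold which is not uniruled, and let $f$ be an endomorphism without first integral. Then, up to equivariant cover,*
$$(X,f)=(T,f_T)\times(Z,f_Z)\times(P,f_P).$$
*Here $f_T$ is an affine map of a torus, $Z$ is of symplectic type, $f_Z$ is a product of bimeromorphic self-maps of the factors of $Z$, and $P$ is projective with $\kappa(P)=q(P)=0$.*

Uniruled manifolds need not split, and linear groups account for this.

**1.4. Theorem.** *Let $X$ be a compact Kähler manifold with rationally connected quotient $X\dashrightarrow R$. On a suitable model there are connected linear algebraic groups $G_r\subset \operatorname{Aut}(X_r)$, for $r\in R$ general, with the following properties.*

1. *The general orbits are open and dense in the components of the general fibres of $X\dashrightarrow R\times A(X)$.*
2. *If an endomorphism $f$ of $X$ induces $g$ on $R$, there are isogenies $\rho_r:G_r\to G_{g(r)}$ such that $f(\gamma x)=\rho_r(\gamma)f(x)$.*
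3. *Suppose that $f$ has no first integral. Up to equivariant cover, there is an equivariant projective fibration $X\dashrightarrow T\times Z$, with $(T,f_T)$ and $(Z,f_Z)$ as in Theorem 1.3. If $a(T)=0$, we can moreover arrange that*
$$X=(\mathcal P\times F)/G,\qquad f[p,y]=[\tilde h(p),u(y)].$$
*Here $G$ is a connected linear algebraic group, $\mathcal P$ is a meromorphic principal $G$-bundle over $T\times Z$, and $F$ is a projective $G$-variety. The endomorphisms $\tilde h$ and $u$ satisfy $\tilde h(p\gamma)=\tilde h(p)\rho(\gamma)$ and $u(\gamma y)=\rho(\gamma)u(y)$ for an isogeny $\rho:G\to G$.*

Conversely, any data as in (3) define an endomorphism. The theorems make no attempt to classify the rational maps $f_P$ and $u$.

**1.5. Corollary.** *Let $f$ be an endomorphism of a compact Kähler manifold $X$.*

1. *If $a(X)=0$, then $f$ is bimeromorphic if and only if the map $f_T$ of Theorem 1.4 is invertible.*
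2. *If the degree of $f$ exceeds its other dynamical degrees, then an equivariant cover of $X$ is projective over a torus.*

In dimension three we get a meromorphic counterpart of the lists in [HP11].

**1.6. Corollary.** *Let $f$ be an endomorphism without first integral of a non-algebraic compact Kähler threefold $X$. Up to equivariant cover, one of the following holds.*

1. *$X$ is a torus.*
2. *$X$ is the product of an elliptic curve and a K3 surface of algebraic dimension zero, and $f$ is the product of an affine map and an automorphism.*
3. *$X$ is equivariantly fibred in rational curves over a surface $W$, which is a non-algebraic torus or a K3 surface of algebraic dimension zero. If $f$ has degree $e\ge2$ on the fibres, then either $X=W\times\mathbb P^1$, or $W$ is a torus, $X=\mathbb P(\mathcal O\oplus L)$ and $f$ has the form $z\mapsto cz^e$ on the fibres.*

Ramified covers cannot be avoided. Multiplication by two on a two-dimensional torus of algebraic dimension one descends to the Kummer surface, which is simply connected. It acts with degree four on the base of the elliptic fibration. So these surfaces are exceptions to the proposition on elliptic surfaces in §2.4 of the preprint version of [HP11], which we do not use.

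Theorem 1.4(1) and (2) do not depend on the minimal model program. The other results use the existence of good minimal models for Kähler klt pairs (Theorem 2.3), in dimension at most $\dim R$. For $\dim R\le3$ this is due to [CHP16, DH, DO]. In general it rests on the recent preprints [HX26, OAI26, HW26, HL26].

The geometric framework comes from Fujiki [Fuj83], who found the almost homogeneous fibres of Theorem 1.4(1). Our groups are analogues of the Picard–Vessiot groups of differential equations and of the binding groups of model theory. When $B$ is a point, Theorem 1.2(1) is close to Campana's conditional description of manifolds of algebraic dimension zero [Cam26]. Proposition 3.4 is modelled on the splitting of nearly étale maps in [NZ09]. Our contribution is the description of arbitrary meromorphic maps.

*Guide to the reader.* Sections 2 to 4 are preparatory. Theorems 1.2 and 1.3 are proved in Section 5. The main point is to contract all divisors dominating the algebraic reduction, after which every endomorphism is unramified in codimension one along the fibres. Section 6 contains the proofs of Theorem 1.4 and the corollaries, and Section 7 that of Theorem 1.1.

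## 2. Notation and basic results

A *variety* is an irreducible reduced compact complex space in Fujiki's class. We change bimeromorphic models when convenient, and the invariants $q,\kappa,a$ are those of a Kähler resolution. A *fibration* is a dominant meromorphic map with irreducible general fibre. It is *projective* if it is bimeromorphic to a projective morphism. A fibre product always means its main component, and $\mathbb P(V)$ is the space of lines in $V$. "General" means outside a proper analytic subset, and "very general" means outside countably many such subsets.

A Zariski open subset of a normal variety $F$ is *big* if its complement has codimension at least two. A *quasi-étale cover* is a finite map of normal varieties which is étale over a big open subset. These covers correspond to the subgroups of finite index of $\pi_1(F_{\rm reg})$.

The cycle space of a variety has countably many irreducible components, and each is a variety (see [Fuj83]). A morphism of varieties is a topological fibre bundle over a Zariski open subset, compatibly with any given analytic subsets.

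### Endomorphisms

A dominant map $\pi:X\dashrightarrow Y$ is *equivariant* if $\pi\circ f=g\circ\pi$ for an endomorphism $g$ of $Y$. We then call $(Y,g)$ a *factor*. The algebraic reduction is equivariant, since $f$ acts on meromorphic functions. So is the rationally connected quotient, since $f$ maps a general fibre to a rationally connected subvariety through a general point.

**2.1. Lemma.** *If $f$ has no first integral, then neither has any iterate, factor or equivariant cover. Moreover $\kappa(X)\le0$.*

*Proof.* The statement on factors is clear. If $v\circ f^k=v$, the symmetric functions of $v,\dots,v\circ f^{k-1}$ are $f$-invariant. If $v$ is an invariant function on an equivariant cover, the coefficients of its minimal polynomial over the function field of $X$ are invariant under an iterate. In both cases $v$ is constant. Finally, $f$ acts with finite order on the base of the Iitaka fibration [NZ09, Thm. A]. ∎

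### The algebraic reduction

We use two known facts. If $X\to A(X)$ is holomorphic, only finitely many prime divisors of $X$ are *horizontal*, that is, dominate $A(X)$ [FF79]. A fibration with rationally connected general fibre is projective [CH24].

**2.2. Lemma.** *Let $Q$ be a projective variety, $N$ a variety, and $Y\subset Q\times N$ an analytic subset. For general $x\in N$, the fibre $Y_x$ depends only on the image of $x$ in $A(N)$. In particular $A(Q\times N)=Q\times A(N)$.*

*Proof.* For each component $Y'$ of $Y$ dominating $N$, the map $x\mapsto Y'_x$ is meromorphic with values in a Chow variety of $Q$. So it factors through $A(N)$. For the last claim, apply this to graphs of meromorphic functions. ∎

### Minimal models

A normal variety is *strongly $\mathbb Q$-factorial* if every reflexive sheaf of rank one has an invertible reflexive power.

**2.3. Theorem** ([HL26, Thm. 1.1]; see also [HW26, OAI26]). *Let $(X,\Delta)$ be a compact Kähler klt pair with rational boundary, with $X$ not uniruled. There is a bimeromorphic map $X\dashrightarrow X'$, extracting no divisor, to a strongly $\mathbb Q$-factorial compact Kähler klt pair $(X',\Delta')$. The divisor $K_{X'}+\Delta'$ is semiample, of the same Kodaira dimension as $K_X+\Delta$. If $X$ is smooth and $\Delta=0$, then $X'$ is terminal.*

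In particular a compact Kähler manifold which is not uniruled has $\kappa\ge0$.

### Dynamical degrees

Let $X\to Y$ be an equivariant fibration of compact Kähler manifolds with fibres of dimension $d$, and let $\omega$ be a Kähler form on $X$. The relative dynamical degrees are
$$\lambda_p(X/Y)=\lim_{k\to\infty}\Big(\int_{X_y}(f^k)^*\omega^p\wedge\omega^{d-p}\Big)^{1/k},\qquad y\in Y\text{ very general}.$$
When $Y$ is a point, these are the dynamical degrees of $f$. They are bimeromorphic invariants and are log-concave in $p$. One may also compute them with a Kähler form on a singular model, because any two nef and big classes dominate positive multiples of each other.

The *multipliers* are the ratios $\lambda_p/\lambda_{p-1}$ for $1\le p\le d$. They form a multiset $\Lambda(X/Y)$, and $\lambda_p$ is the product of its $p$ largest elements. The product formula [DN11, DNT12] says that equivariant generically finite maps preserve multipliers and that
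$$\Lambda(X)=\Lambda(Y)\sqcup\Lambda(X/Y).$$
So multipliers are additive in towers.

The definition involves only the maps between very general fibres. Hence $\Lambda(X/Y)$ is unchanged by a dominant equivariant base change, and by restriction over an invariant subvariety of $Y$ through a very general point.

## 3. Varieties with trivial canonical class

We call a variety *$K$-trivial* if it is normal, Kähler and klt, with torsion canonical sheaf. It is *irreducible symplectic* if, on every quasi-étale cover, the algebra of reflexive forms is generated by the pull-back of one symplectic form. *Irreducible Calabi–Yau* varieties are defined in the same way with a volume form, in dimension at least three. They are projective, since $h^{2,0}=0$.

**3.1. Theorem** ([BGL22, CGGN22]). *Let $F$ be $K$-trivial, with tangent sheaf $\Theta_F$. Then $h^0(\Theta_F)=q(F)$, and there is a quasi-étale cover*
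$$\nu:T\times Y\to F,\qquad Y=Y_1\times\dots\times Y_s,$$
*where $T$ is a torus and each $Y_i$ is irreducible symplectic or Calabi–Yau. On any quasi-étale cover $F_1$ of $T\times Y$, all vector fields and one-forms come from $T$, and*
$$\operatorname{End}(\Theta_{F_1})=\operatorname{Mat}_{\dim T}(\mathbb C)\times\mathbb C^s.$$

The statements on tensors follow from the Bochner principle, as the holonomy of each $Y_i$ is a full group $\mathrm{Sp}$ or $\mathrm{SU}$.

Choose $F_1$ Galois over $F$. The subsheaf spanned by its vector fields is Galois invariant. It descends to a foliation on $F$, independent of all choices, which we call the *torus foliation*. Its general leaves have closures $\nu(T\times\{y\})$, which we also call leaves. They are the general fibres of a morphism, obtained by dividing the Stein factorisation of $F_1\to Y$ by the Galois group.

**3.2. Lemma.** *An irreducible symplectic variety $Y$ has a quasi-étale cover which has no non-trivial quasi-étale cover.*

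*Proof.* The variety $Y$ has a projective locally trivial deformation [BL22, §6], and such a deformation preserves the topology of the pair $(Y,Y_{\rm reg})$ [AV21, Prop. 5.1]. So [GKP16, Thm. 1.5] gives a quasi-étale cover $Y'$ all of whose quasi-étale covers are étale. Every quasi-étale cover of $Y$ has $\chi(\mathcal O)=\frac12\dim Y+1$. Hence the étale covers of $Y'$ are trivial. ∎

Let $Z$ be of symplectic type. Then $a(Z)=0$. Every generically finite dominant map to $Z$ is bimeromorphic, because it has no branch divisor. Every quasi-étale cover of $T\times Z$ has the form $T'\times Z$.

**3.3. Lemma.** *Let $f$ be an endomorphism of a $K$-trivial variety $F$.*

1. *If $F$ is terminal, then $f$ contracts no divisor.*
2. *If $f$ contracts no divisor, it is a local biholomorphism from a big open subset $U\subset F_{\rm reg}$ to $F_{\rm reg}$. Moreover, every quasi-étale cover of $F$ is dominated by a Galois one to which $f$ lifts.*

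*Proof.* Let $\eta$ be a nowhere vanishing pluricanonical form. Since $F$ is klt, the volume form defined by $\eta$ has finite mass, and so has that defined by $f^*\eta$.

In case (1), take a resolution $\mu:\tilde F\to F$ with divisorial exceptional locus. The form $\mu^*\eta$ is holomorphic and vanishes on that locus. The map $\mu^{-1}f$ is holomorphic on a big open set, so $f^*\eta$ is holomorphic and hence a non-zero multiple of $\eta$. Thus on a big open set $\mu^{-1}f$ is a local biholomorphism avoiding the exceptional locus. This proves (1).

In case (2), $f$ maps a big open subset $U\subset F_{\rm reg}$ holomorphically to $F_{\rm reg}$. Again $f^*\eta$ is a non-zero multiple of $\eta$, so $f|_U$ is a local biholomorphism. It induces an endomorphism of the finitely generated group $\pi_1(U)=\pi_1(F_{\rm reg})$. The intersection of all subgroups of index at most $k$ is normal, of finite index, and stable under every endomorphism. So $f$ lifts to the corresponding cover. The lift is meromorphic, as its graph is a component of the preimage of the graph of $f$. ∎

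**3.4. Proposition.** *Let $f$ be an endomorphism of a $K$-trivial variety $F$ which contracts no divisor. Then the cover $T\times\prod Y_i$ of Theorem 3.1 can be chosen so that an iterate of $f$ lifts to a product of endomorphisms of the factors.*

*Proof.* By Lemma 3.3, $f$ lifts to an endomorphism $f_1$ of a quasi-étale cover $F_1$ of some product as in Theorem 3.1. On a big open set, $df_1$ identifies $\Theta_{F_1}$ with $f_1^*\Theta_{F_1}$. Pulling back and extending by reflexivity defines an injective endomorphism of the algebra $\operatorname{End}(\Theta_{F_1})$, hence an automorphism. After iteration it fixes the central idempotents. Then $df_1$ preserves the summand of $\Theta_{F_1}$ belonging to each factor.

Let $F_1\to T'$ and $F_1\to Y_i'$ be the Stein factorisations of the projections. Their targets are quasi-étale over the original factors, since an étale cover of a product of manifolds is topologically locally trivial over each factor. Their fibres are tangent to sums of the summands above, so $f_1$ descends to each target. Thus
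$$F_1\to F_2:=T'\times\prod Y'_i$$
is quasi-étale and equivariant for a product map $f_2$. The factors of $f_2$ contract no divisor.

A subgroup of finite index in a product of groups contains a product of subgroups of finite index. So Lemma 3.3, applied to each factor, gives a product of Galois covers $F_3\to F_2$ which dominates $F_1$ and to which $f_2$ lifts as a product. Composing with a deck transformation, we make this lift compatible with $f_1$ at one general point, hence everywhere. Deck transformations are products too. ∎

## 4. Torus fibrations

**4.1. Proposition.** *Let $\pi:Y\to B$ be an equivariant fibration onto a projective variety. Suppose that its general fibres are abelian varieties of dimension $m>0$ with a monodromy invariant polarisation. If $f$ has no first integral, then some equivariant cover of $Y$ has $q>0$.*

*Proof.* Let $g$ be the induced map on $B$, and put $\mathbb V=R^1\pi_*\mathbb Z$ over the smooth locus. Between general fibres $f$ is affine, of some degree $\delta$. So over a Zariski open set it gives an inclusion $g^*\mathbb V\to\mathbb V$ of index $\delta$.

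Fix a prime $\ell>96m$ not dividing $\delta$. Let $B_\ell\to B$ be the Galois cover defined by the kernel of the monodromy of $\mathbb V/\ell$. Since $g^*(\mathbb V/\ell)\simeq\mathbb V/\ell$, the map $g$ lifts to an endomorphism $g_\ell$ of $B_\ell$. Thus $Y_\ell=Y\times_BB_\ell$ is an equivariant cover.

Let $A_b$ be the Albanese variety of $Y_b$. By Zarhin's trick, the varieties $(A_b\times A_b^\vee)^4$ form a principally polarised family, and over $B_\ell$ it has a level $\ell$ structure. Its classifying map $j:B_\ell\dashrightarrow\mathcal A_{8m}(\ell)$ is rational by Borel's theorem. Every subvariety of $\mathcal A_n(\ell)$ is of general type when $\ell>12n$ [Bru20, Thm. 1.6]. There are only finitely many dominant maps from $B_\ell$ to a given variety of general type [KO75]. So two of the maps $j\circ g_\ell^k$ agree, and $j\circ g_\ell^k=j$ for some $k>0$.

By Lemma 2.1, $j$ is constant. As $\mathcal A_{8m}(\ell)$ is a fine moduli space, $\mathbb V$ has trivial monodromy on $B_\ell$. The global invariant cycle theorem gives $q(Y_\ell)\ge m$. ∎

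The next statement will be applied to fibrations in torus quotients.

**4.2. Proposition.** *Let $\pi:X\to S$ be an equivariant fibration with $X$ normal and Kähler. Suppose that $f$ induces a holomorphic map on almost every fibre. Then the $\lambda_p(X/S)$ are algebraic integers.*

*Proof.* We may assume $S$ smooth. For general $s$, the fibre over $s$ of the graph of $f$ is the graph of $f|_{X_s}$. So the graph is finite over $X$ above a Zariski open subset $S^0\subset S$, and $f$ is holomorphic there by normality. Shrink $S^0$ so that $\pi$ is a topological bundle over it.

The finitely generated group $H^0(S^0,R^{2p}\pi_*\mathbb Z)$ does not change if $S^0$ is shrunk further. Therefore $f^*$ defines an endomorphism $M$ of this group, and for very general $s$
$$\int_{X_s}(f^k)^*\omega^p\wedge\omega^{d-p}=\int_{X_s}M^k[\omega^p]\cdot[\omega^{d-p}].$$
This sequence satisfies a monic linear recurrence over $\mathbb Z$. Its growth rate is the modulus of an algebraic integer, hence an algebraic integer. ∎

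## 5. Non-uniruled manifolds

### Proof of Theorem 1.2

*Step 1. Contracting the horizontal divisors.* Take a smooth Kähler model $X_0$ with holomorphic algebraic reduction $\pi:X_0\to B_0$. Let $D$ be the sum of the horizontal prime divisors, and let $H$ be a hyperplane section of $B_0$. For small rational $\varepsilon>0$, the pair defined by $\Delta_0=\varepsilon(D+\pi^*H)$ is klt. Since $\kappa(X_0)\ge0$, we have $\kappa(K_{X_0}+\Delta_0)=a(X_0)$.

Let $(X,\Delta)$ be the model given by Theorem 2.3. The fibration $\psi:X\to B$ defined by $K_X+\Delta$ is the algebraic reduction. On a general fibre, $K_X$ and $\Delta$ are both $\mathbb Q$-effective and their sum is torsion. So the general fibre is $K$-trivial and does not meet $\Delta$. Since $X_0\dashrightarrow X$ extracts no divisor, **$X$ has no horizontal divisor**.

*Step 2. The very general fibre.* Let $F=X_b$ be very general, and let $\nu:T\times Y\to F$ be as in Theorem 3.1. We claim that $Y$ contains no divisor. Then no factor of $Y$ is projective, so all are symplectic, and Lemma 3.2 gives (1).

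Suppose that $D_Y\subset Y$ is a prime divisor, and put $E=\nu(T\times D_Y)$. This divisor is invariant under the torus foliation. So $\nu^{-1}(E)$ is invariant under $T$, and a general leaf is disjoint from $E$. Let $\tilde X\to X$ be a resolution which is an isomorphism over $X_{\rm reg}$. Let $\tilde F$ be its fibre over $b$, and $\tilde E\subset\tilde F$ the strict transform of $E$.

We first show that the connected component of the cycle space of $\tilde F$ through $\tilde E$ is the linear system $|\tilde E|$. Let $E'$ belong to this component, and put $L=\mathcal O(E'-\tilde E)\in\operatorname{Pic}^0(\tilde F)$. For general $y\in Y$, resolve $\nu(\cdot,y)$ to a morphism $j_y:T_y\to\tilde F$, where $T_y$ is a modification of $T$. Its image avoids $\tilde E$ and is not contained in $E'$. So $j_y^*E'$ is effective and homologically trivial, hence zero, and $j_y^*L$ is trivial.

The homomorphism $j_y^*:\operatorname{Pic}^0(\tilde F)\to\operatorname{Pic}^0(T)$ does not depend on $y$. Its kernel is finite, because $\nu^*$ embeds the one-forms of $\tilde F$ into those of $T$. By connectedness $L$ is trivial, as asserted.

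Now let $\mathcal D$ be an irreducible component of the relative cycle space of $\tilde X/B$ containing $|\tilde E|$. Since $b$ is very general, $\mathcal D$ dominates $B$ and $\mathcal D_b$ is a general fibre. One of its connected components is $|\tilde E|$. Hence the Stein factorisation of a resolution of $\mathcal D\to B$ has rationally connected general fibre, and $\mathcal D$ is Moishezon.

It follows that $\mathcal D$ is covered by subvarieties which dominate $B$ and are generically finite over it. The cycles parametrised by such a subvariety sweep out a divisor of $\tilde X$. By Step 1, the horizontal components of this divisor are exceptional over $X$. So a general member of $\mathcal D$, and then every member, lies in the exceptional locus. But $\tilde E$ does not. This proves the claim.

*Step 3. The maps between fibres.* There are proper analytic subsets $\Sigma_1,\Sigma_2\subset X$, containing the singular locus, such that $f:X\setminus\Sigma_1\to X\setminus\Sigma_2$ is a finite étale covering. By Step 1 they meet a general fibre in codimension at least two. So $f$ induces a finite étale covering between big open subsets of $X_b$ and $X_{g(b)}$.

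Pull back the cover $T_{g(b)}\times Z_{g(b)}$ to $X_b$. After replacing $T_b$ by an étale cover, $T_b\times Z_b$ dominates a component of this pull-back. We obtain a lift
$$T_b\times Z_b\dashrightarrow T_{g(b)}\times Z_{g(b)}$$
which is a finite étale covering between big open subsets. It therefore factors through an isomorphism in codimension one
$$\phi:T_b\times Z_b\dashrightarrow T'\times Z_{g(b)},$$
where $T'\to T_{g(b)}$ is étale.

The map $\phi$ identifies the Albanese maps, so its first component is an affine isomorphism $T_b\to T'$. It also identifies the spaces of vector fields, which are those of the tori. So its second component is constant along $T_b$ and defines a bimeromorphic map $Z_b\dashrightarrow Z_{g(b)}$. ∎

### Proof of Theorem 1.3

Every equivariant cover of $X$ is non-uniruled and has no first integral, so it has $\kappa=0$. By Theorem 2.3 it has a terminal $K$-trivial model, and by Theorem 3.1 its irregularity is at most $\dim X$. Choose an equivariant cover of maximal irregularity. By Lemma 3.3 and Proposition 3.4, we may assume that
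$$(X,f)=(T,f_T)\times\prod(Y_i,f_i).$$
The map $f_T$ is affine, like every meromorphic self-map of a torus. No $f_i$ has a first integral. By maximality,
$$\text{every equivariant cover of }(Y_i,f_i)\text{ has }q=0.\tag{$*$}$$

Let $P$ be a projective model of the product of the Moishezon factors $Y_i$. Each remaining $Y_i$ is symplectic, and there are two cases.

*First case: $0<a(Y_i)<\dim Y_i$.* We show that this is impossible. Let $Y$ be a minimal model of a resolution of $Y_i$. The top power of the two-form $\sigma$ is a non-zero section of the torsion sheaf $K_Y$, so $\sigma$ is symplectic on $Y_{\rm reg}$.

Let $M\subset Y$ be the strict transform of a general hyperplane section of $A(Y)$, and apply Theorem 2.3 to $(Y,\varepsilon M)$. We get a klt model $Y'$ whose algebraic reduction $Y'\to B$ is holomorphic. As no divisor is extracted, $Y'$ is *primitive symplectic*: it has rational singularities, $q=0$, and its reflexive two-forms are the multiples of a symplectic form.

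By Matsushita's theorem, in the form given in [KL25, §2.3], a general fibre of $Y'\to B$ is a Lagrangian abelian variety contained in $Y'_{\rm reg}$. Consider the image of $H^2$ of a resolution of $Y'$ in $H^2$ of this fibre. It is rational, of type $(1,1)$, and contains a Kähler class. So it contains a monodromy invariant polarisation. Now Proposition 4.1 contradicts $(*)$.

*Second case: $a(Y_i)=0$.* By Step 1 of the preceding proof, $Y_i$ has a $K$-trivial model without divisors. Proposition 3.4 applies to this model and gives an equivariant cover $T'\times\prod Y'_j$ with a product map. By $(*)$, $T'$ is a point. The $Y_j'$ contain no divisors, so they are symplectic. By Lemmas 3.2 and 3.3 we may assume that they are of symplectic type. Their endomorphisms are then bimeromorphic.

The product of all the $Y'_j$ obtained in this way is the required $Z$. ∎

## 6. Uniruled manifolds

### The Galois group of a vector bundle

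Let $V$ be a vector bundle of rank $n$ on a compact Kähler manifold $W$. Its frame bundle $\mathrm{Fr}(V)=\operatorname{Isom}(\mathbb C^n,V)$ is Zariski open in $\mathbb P(V^{\oplus n}\oplus\mathcal O)$. Let
$$\theta:\mathrm{Fr}(V)\dashrightarrow H$$
be the algebraic reduction of this compactification.

By Lemma 2.2, the right action of $\mathrm{GL}_n$ on frames descends to a rational action on $H$. By Weil's regularisation theorem, we may replace $H$ by an algebraic variety, not necessarily complete, on which the action is regular. By equivariance, $\theta$ is then holomorphic over a Zariski open subset of $W$. For $w$ in this subset and a frame $p$ of $V_w$, put
$$\operatorname{Gal}(V)_w=\{\gamma\in \mathrm{GL}(V_w):\theta(\gamma p)=\theta(p)\}=p\operatorname{Stab}(\theta(p))\,p^{-1}.$$

This algebraic group does not depend on $p$. After pull-back to $\mathrm{Fr}(V)$, the family of these groups comes from the stabiliser scheme over $H$. It is therefore constructible in $\mathbb P(\operatorname{End}V\oplus\mathcal O)$. So are the families obtained from it by canonical algebraic constructions, such as identity components and centres.

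**6.1. Proposition.** *Let $E$ be a representation of $\mathrm{GL}_n$, with associated bundle $E(V)$, and let $Y\subset\mathbb P(E(V))$ be a subvariety dominating $W$. For general $w$, the fibre $Y_w$ is stable under $\operatorname{Gal}(V)_w$. On a Zariski open subset of $Y$, two points of $Y_w$ lie in the same orbit if and only if they have the same image in $A(Y)$.*

*Proof.* By Lemma 2.2, the subset $p^{-1}(Y_w)\subset\mathbb P(E)$ depends only on $\theta(p)$. By equivariance this holds for all frames over a general $w$. So $Y_w$ is stable. The same argument applies to the graph of a meromorphic function on $Y$, which lies in $\mathbb P(E(V)^{\oplus2})$. Hence meromorphic functions are constant on orbits.

Conversely, let $J\subset\mathbb P(E)\times H$ be the closure of the set of pairs $(p^{-1}y,\theta(p))$, where $y\in Y_w$ and $p$ is a frame at $w$. It is an irreducible algebraic variety, stable under $\mathrm{GL}_n$. By Rosenlicht's theorem, invariant rational functions separate the orbits in an open subset of $J$. These functions descend to meromorphic functions on $Y$. If they agree at $y,y'\in Y_w$, then
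$$(p^{-1}y',\theta(p))=((pa)^{-1}y,\theta(pa))$$
for some $a\in\mathrm{GL}_n$. Thus $\gamma=pap^{-1}$ lies in $\operatorname{Gal}(V)_w$, and $\gamma y'=y$. ∎

**6.2. Lemma.** *The following holds at general points $w$.*

1. *The group $\operatorname{Gal}(V\oplus V')_w$ preserves both summands and maps onto $\operatorname{Gal}(V)_w$.*
2. *If $g:W'\to W$ is surjective and generically finite, then $\operatorname{Gal}(g^*V)_w$ is a subgroup of finite index of $\operatorname{Gal}(V)_{g(w)}$.*

*Proof.* (1) The summands are stable by Proposition 6.1. The compactification of $\mathrm{Fr}(V)$ lies in a projective bundle associated with $V\oplus V'$. By the same proposition, the general orbits of $\operatorname{Gal}(V\oplus V')_w$ on $\mathrm{Fr}(V)_w$ are the fibres of $\theta$. These are the orbits of $\operatorname{Gal}(V)_w$, and $\mathrm{GL}(V_w)$ acts freely on frames.

(2) The algebraic reduction of $\mathrm{Fr}(g^*V)$ is generically finite over $H$, compatibly with the action of $\mathrm{GL}_n$. So its general stabilisers have finite index in those of $H$. ∎

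### Proof of Theorem 1.4

*Parts (1) and (2).* The argument works for any projective fibration $X\to W$ and any endomorphism $f$ which descends to an endomorphism $g$ of $W$.

After modifications we may assume that $X\subset\mathbb P(V)$, with $X_w$ spanning $V_w$ for general $w$. Let $G_w\subset\mathrm{PGL}(V_w)$ be the image of the identity component of $\operatorname{Gal}(V)_w$. It acts faithfully on the irreducible variety $X_w$. Proposition 6.1 gives (1).

Take a modification of the source on which $g$ is holomorphic. The graph of $f$ is a subvariety of
$$\mathbb P(V)\times_W\mathbb P(g^*V)\subset\mathbb P\big((V\oplus g^*V)^{\otimes2}\big).$$
By Proposition 6.1, the map $f_w:X_w\dashrightarrow X_{g(w)}$ is equivariant under $\operatorname{Gal}(V\oplus g^*V)_w$. By Lemma 6.2, the identity component of this group maps onto both $G_w$ and $G_{g(w)}$. An element acting trivially on $X_w$ acts trivially on $X_{g(w)}$, since $f_w$ is dominant.

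We obtain a surjection $\rho_w:G_w\to G_{g(w)}$ for which $f_w$ is equivariant. It is an isogeny, because the two groups have the same dimension. The graphs of the $\rho_w$ form a constructible family.

*Part (3).* Theorem 1.3 gives an equivariant cover $T\times Z\times P$ of $R$. The pull-back of $X$ to it is an equivariant cover of $X$, and it is projective over $W=T\times Z$. Write $h=f_T\times f_Z$.

Suppose that $a(T)=0$. Then $W$ contains no divisor and $a(W)=0$. Use the notation above on a resolution of $W$. Invariant functions on $H$ descend to $W$, so $H$ has a dense orbit. The fibre of $\theta$ over a point of this orbit is irreducible, and it is a principal bundle over a Zariski open subset of $W$. Let $\mathcal P$ be its image in the bundle of projective frames, and $G\subset\mathrm{PGL}_n$ its structure group. The bundle $\mathcal P$ is *meromorphic*, in the sense that it is Zariski open in a subvariety of $\mathbb P(V^{\oplus n})$.

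By Proposition 6.1, $a(\mathcal P)=0$. Hence $F=p^{-1}(X_w)$ is independent of $p\in\mathcal P$, and $X$ is bimeromorphic to $(\mathcal P\times F)/G$.

For general $w$, the maps $p'^{-1}f_wp$, with $p\in\mathcal P_w$ and $p'\in\mathcal P_{h(w)}$, form one $G\times G$-orbit in the Chow variety of $F\times F$. By Lemma 2.2 this orbit is independent of $w$. Choose a map $u$ in it, so that
$$f_w\circ p=p'\circ u$$
for some pair $(p,p')$ over each general $w$.

The set of such pairs is stable under $\operatorname{Gal}(V\oplus h^*V)_w$. By Lemma 6.2, every $p\in\mathcal P_w$ therefore occurs. It determines $p'$, since $u$ is dominant and $F$ spans $\mathbb C^n$. Put $\tilde h(p)=p'$. This map has constructible graph, so it is meromorphic. Comparing the equations for $p$ and $p\gamma$ gives a unique $\rho(\gamma)\in G$ with
$$u\circ\gamma=\rho(\gamma)\circ u,\qquad \tilde h(p\gamma)=\tilde h(p)\rho(\gamma).$$
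The map $\rho$ is a homomorphism, and by (2) it is an isogeny on the identity component $G^0$.

It remains to make $G$ connected. The quotient $\mathcal P/G^0$ is an equivariant cover of $W$. As $W$ has no divisor, it is bimeromorphic to some $T'\times Z$, and the lifted map is again a product. After this base change, $\mathcal P$ is a principal $G^0$-bundle. ∎

### Proof of Corollary 1.5

(1) We use Theorem 1.4(3). We have $\deg f=\deg f_T\cdot\deg u$. Assume that $f_T$ is invertible; we must show that $\deg u=1$.

Let $C$ be the Picard group of a resolution of $W=T\times Z$, modulo the classes of divisors. The bimeromorphic map $h$ acts on $C$ by an automorphism. The image of $\operatorname{Pic}^0(T)$ is a stable subgroup with finitely generated quotient. Since $f_T$ acts invertibly on $H^1(T,\mathbb Z)$, the map $h^*:C\to C$ is annihilated by a monic polynomial $\Phi\in\mathbb Z[t]$ with $\Phi(0)=\pm1$.

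A character $\chi$ of $G$ is a subquotient of a representation of $\mathrm{PGL}_n$. So the associated line bundle extends meromorphically, and defines a class $L_\chi\in C$. The homomorphism $\chi\mapsto L_\chi$ is injective: a meromorphic section of $L_\chi$ is a meromorphic function on $\mathcal P$, and $a(\mathcal P)=0$. Moreover $h^*L_\chi=L_{\chi\circ\rho}$. Hence $\Phi(\rho^*)=0$, and $\rho^*$ is bijective on characters.

Let $G_1$ be the common kernel of the characters. Then $\rho$ is bijective on the torus $G/G_1$. It is also bijective on $G_1$, which is connected with finite fundamental group. So $\rho$ is an automorphism.

Since $a(X)=0$, the group $G$ has a dense orbit in $F$. For $y$ in this orbit, $\rho$ embeds the stabiliser of $y$ into the conjugate stabiliser of $u(y)$. This embedding is onto, so $u$ is birational.

(2) By log-concavity all multipliers of $f$ exceed $1$, and so do those of every factor. A first integral would give a factor with multiplier $1$, so Theorem 1.4(3) applies. The multipliers of $f_Z$ have product $1$, so $Z$ is a point. ∎

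### Proof of Corollary 1.6

If $X$ is not uniruled, Theorem 1.3 gives (1) or (2). Otherwise $R$ is a non-algebraic surface, and Theorem 1.3 gives the fibration over $W$. Suppose that $e\ge2$.

If $G_w$ has positive dimension, $f_w$ induces an étale covering of degree $e$ between the open orbits. These cannot be $\mathbb C$ or $\mathbb P^1$, so $G_w=\mathbb C^*$. Its two fixed points define an equivariant cover of $W$, to which we apply Theorem 1.3 again. Then $X$ has two invariant sections, so it is bimeromorphic to $\mathbb P(\mathcal O\oplus L)$ and $f_w$ is a monomial. Since $a(X)=a(W)$, Corollary 1.5 shows that $W$ is a torus.

Suppose that $G_w$ is trivial. If $a(W)=0$, Theorem 1.4(3) gives $X=W\times\mathbb P^1$. Otherwise $W$ is a torus with algebraic reduction $W\to E$, and $A(X)$ is a ruled surface over $E$. We get a map $X\dashrightarrow W\times\mathbb P^1$ of some finite degree $\delta$. Every divisor of $W\times\mathbb P^1$ comes from $E\times\mathbb P^1$. So this map is étale over the general fibre of $W\times\mathbb P^1\to E\times\mathbb P^1$, which is an elliptic curve.

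Make the equivariant base change $W\to W$ given by multiplication by $\delta$. The covers of these elliptic curves become trivial, so the new threefold $X'$ is bimeromorphic to $W\times_EA(X')$. As $A(X')$ is ruled over $E$, this is $W\times\mathbb P^1$. ∎

## 7. Dynamical degrees

We treat the three kinds of fibres separately. Replacing $f$ by an iterate does not affect the statements.

### Linear groups

Let $X\dashrightarrow I$ be the Stein factorisation of $X\dashrightarrow R\times A(X)$. By Lemma 2.2 the image of the latter map is $R\times_{A(R)}A(X)$. Hence
$$\Lambda(X/A(X))=\Lambda(X/I)\sqcup\Lambda(R/A(R)).\tag{$**$}$$

**7.1. Lemma.** *The elements of $\Lambda(X/I)$ are algebraic integers.*

*Proof.* Let $\mathcal G\to R$ be the compactified family of the groups $G_r$, with its endomorphism $\rho$. By Theorem 1.4, the map
$$\mathcal G\times_RX\dashrightarrow X\times_IX,\qquad(\gamma,x)\mapsto(\gamma x,x),$$
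is dominant and equivariant over the second factor $X$. By base change and the product formula, $\Lambda(X/I)\subset\Lambda(\mathcal G/R)$.

Consider $\mathcal G\to\operatorname{Ad}\mathcal G\subset\operatorname{End}(\operatorname{Lie}\mathcal G)$. On the target, $\rho$ acts through conjugation by $d\rho$. This is linear on the fibres over $R$, so the corresponding multipliers equal $1$.

The components of the fibres of $\mathcal G\to\operatorname{Ad}\mathcal G$ are the orbits of the family $\mathcal Z$ of connected centres. By the argument of the first paragraph, the remaining multipliers belong to $\Lambda(\mathcal Z/R)$. Write $\mathcal Z=\mathcal S\times_R\mathcal U$, where $\mathcal S$ is a family of algebraic tori and $\mathcal U$ is unipotent. On $\mathcal U$ the map $\rho$ is again linear.

The character lattices of $\mathcal S$ form a local system $\mathbb L$ on a Zariski open subset of $R$. Its monodromy is finite, since it permutes the weights of a faithful representation. The isogenies give $g^*\mathbb L_{\mathbb Q}\simeq\mathbb L_{\mathbb Q}$, so $g$ lifts to the Galois cover $R'$ defined by the kernel of the monodromy.

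Over $R'$ we have $\mathcal S=R'\times(\mathbb C^*)^s$, and $\rho$ acts on the second factor by a fixed monomial map. Its multipliers are the moduli of the eigenvalues of an integer matrix [FW12, Lin12]. ∎

### Symplectic varieties

**7.2. Lemma.** *Let $f$ be a bimeromorphic self-map of an irreducible symplectic variety $Y$ with $a(Y)=0$. Then its multipliers are algebraic units.*

*Proof.* By Theorem 2.3 we may replace $Y$ by a terminal, strongly $\mathbb Q$-factorial, primitive symplectic model, of dimension $2m$. Then $f$ is an isomorphism in codimension one. Let $\mathfrak q$ be the Beauville–Bogomolov form [BL22, §5], which is hyperbolic on $H^{1,1}(Y,\mathbb R)$.

For a resolution $\tilde Y$, the space $H^2(\tilde Y,\mathbb Q)$ is the direct sum of $H^2(Y,\mathbb Q)$ and the span of the exceptional divisors. To see this, let $c\in H^4(Y,\mathbb Q)$ be the class dual to $\mathfrak q$. By the Fujiki relation, the form $\int\alpha\beta c^{m-1}$ restricts to a non-zero multiple of $\mathfrak q$ on $H^2(Y)$. The orthogonal complement of $H^2(Y)$ for this form is rational of type $(1,1)$. So it is spanned by classes of line bundles, and strong $\mathbb Q$-factoriality gives the assertion.

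Consequently $f^*$ acts on $H^2(Y,\mathbb Q)$ as a Hodge isometry which preserves a lattice, and $(f^k)^*=(f^*)^k$. Thus $\lambda_1(f)$ is the spectral radius of $f^*$ on $H^{1,1}$. Since $Y$ is not projective, $\mathfrak q$ is negative semidefinite on $\operatorname{NS}(Y)$ [BL22, Thm. 6.9].

Suppose first that $\mathfrak q$ is degenerate on $\operatorname{NS}(Y)$. Its kernel is a rational isotropic line, on which $f^*$ acts by $\pm1$. An isometry of a hyperbolic space with this property has spectral radius $1$. So all dynamical degrees equal $1$.

Otherwise $\operatorname{NS}(Y)$ is negative definite, and after iteration $f^*$ acts trivially on it. For a Kähler class $\omega$, the class $f^*\omega-\omega$ is then orthogonal to $\operatorname{NS}(Y)$. It has degree zero on every curve, because curve classes are dual under $\mathfrak q$ to elements of $\operatorname{NS}(Y)_{\mathbb Q}$.

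On a resolution of the graph of $f$, with projections $p_1,p_2$, write $p_2^*\omega=p_1^*f^*\omega-E$. The divisor $E$ is exceptional for both projections. Now $-E$ is $p_1$-nef and $E$ is $p_2$-nef, so $E=0$ by the negativity lemma. Hence $p_1$ and $p_2$ contract the same curves, and $f$ is an automorphism.

It lifts to a functorial Kähler resolution. Its dynamical degrees are therefore moduli of eigenvalues of invertible integer matrices, hence units. ∎

### Tori

**7.3. Lemma.** *Let $\psi:X\to B$ be the model of Theorem 1.2. There is a fibration $X\dashrightarrow S$ over $B$ whose restriction to almost every fibre $X_b$ defines the torus foliation.*

*Proof.* Choose a Zariski open subset $B^0\subset B$ over which the fibres are $K$-trivial and $\psi$ is a topological bundle, compatibly with the singular loci. The irregularity of a $K$-trivial variety is half the first Betti number of any big smooth open subset. The number $\dim T_b$ is the maximal irregularity of a quasi-étale cover of $X_b$. It is therefore constant on $B^0$.

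Over a small ball in $B^0$, a Galois cover of one fibre with this maximal irregularity extends to a Galois cover of the whole family. By Theorem 3.1, the vector fields on the general fibres of this cover span the torus foliations. By generic base change they come from relative vector fields. So the torus foliations of almost all fibres are induced by a foliation over the ball. These foliations glue to a foliation $\mathcal F$ on $\psi^{-1}(B^0)$.

The general leaves in $X_b$ are the general fibres of a morphism, so they fill an open subset of the cycle space of $X_b$. By countability, there is an irreducible component $S$ of the relative cycle space such that $S_b$ contains such an open subset for a set of $b$ of positive measure. Tangency to $\mathcal F$ is an analytic condition over $B^0$, so the general member of $S$ is a leaf. A general point of $X$ lies on exactly one leaf, which gives $X\dashrightarrow S$. ∎

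### Proof of Theorem 1.1

*Step 1. If $f$ has no first integral, all elements of $\Lambda(X/A(X))$ are algebraic integers.*

By $(**)$ and Lemma 7.1, it suffices to consider $R$. By Theorem 1.3, after iteration,
$$\Lambda(R/A(R))\subset\Lambda(T)\sqcup\Lambda(Z).$$
The multipliers of $f_T$ are the numbers $|\alpha|^2$, where $\alpha$ runs through the eigenvalues of its linear part. These are algebraic integers, and Lemma 7.2 handles $Z$.

*Step 2. The general case.*

Replace $R$ by the model $R\to B$ of Theorem 1.2, and let $R\dashrightarrow S$ be given by Lemma 7.3. By Theorem 1.2(2), this fibration is equivariant.

Consider its normalised graph over a Kähler resolution of $S$. Almost every fibre is the normalisation of a leaf, so it is the image of a torus under a finite map. The maps between these fibres lift to affine maps of the tori, so they are holomorphic. By Proposition 4.2, the $\lambda_p(R/S)$ are algebraic integers.

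Almost every fibre $S_b$ is dominated by $Z_b$, so $a(S_b)=0$. By [AC08, Thm. 4.1], after iteration there is a fibration $B\dashrightarrow C$ whose very general fibre $B_c$ is invariant and contains a Zariski dense orbit. Let $S_c\to B_c$ be the restriction of $S\to B$. For almost every $c$, all meromorphic functions on $S_c$ come from $B_c$. Thus $A(S_c)=B_c$, and the map on $S_c$ has no first integral. By Step 1, the elements of $\Lambda(S/B)=\Lambda(S_c/B_c)$ are algebraic integers.

Finally,
$$\Lambda(X/A(X))=\Lambda(X/I)\sqcup\Lambda(R/S)\sqcup\Lambda(S/B).$$
So each $\lambda_p(X/A(X))$ is a product $\lambda_i(X/I)\,\lambda_j(R/S)\,\lambda_k(S/B)$ of algebraic integers. If $a(X)\le1$, the dynamical degrees on $A(X)$ are integers, and the product formula gives the last assertion. ∎
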